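\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{On the fundamental group of II$_1$ factors\\ with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Connes, a II$_1$ factor with property (T) has a
countable fundamental group. We prove that this group can be
nontrivial. The simplest examples are crossed products of a
noncommutative torus by the theta group, acting through quantum cat
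maps, when Planck's constant is a quadratic irrational. We also show
that every finitely generated group of positive reals, and the group of
all positive algebraic numbers, is contained in the fundamental group of
a factor with property (T).
\end{abstract}

\noindent Mathematics Subject Classification: 46L36, 22D55, 11F27, 81Q50

\section{Introduction}

The fundamental group $\F(M)$ of a II$_1$ factor $M$ was introduced by
Murray and von Neumann~\cite{MvN43}. It consists of the numbers $t>0$
for which $M$ is isomorphic to its amplification $M^t$. The first
restriction on it was found by Connes~\cite{Con80}: if $M$ has property
(T), then $\F(M)$ is countable (see also~\cite{CJ85}). Popa later showed
that every countable subgroup of $\R_+^\times$ is the fundamental group
of some factor~\cite{Pop06b}, but his examples do not have property (T).

Popa conjectured that $\F(M)=\{1\}$ when $M$ is the algebra of a Kazhdan
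group with infinite conjugacy classes~\cite{Pop07}. The first factors
with property (T) and trivial fundamental group were found by Chifan,
Das, Houdayer and Khan~\cite{CDHK24}, and many more were constructed
in~\cite{CIOS23,CDI23}. These works leave open the question whether
property (T) by itself forces $\F(M)$ to be trivial, and we know of no
earlier example in which it is not. Our aim is to show that such
examples exist, and that their fundamental groups can contain any given
positive real number.

The starting point comes from the theory of quantum cat maps~\cite{HB80}.
The propagator of a linear symplectic map obeys an exact Egorov theorem,
which determines it only up to a phase. Mezzadri~\cite{Mez02} proved
that on the theta group the phases can be chosen so that the propagators
form a true representation. We apply this idea to the propagators on
$L^2(\R^n)$. They act simultaneously on two commuting noncommutative
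tori, whose Planck constants are $\alpha$ and $1/\alpha$.
Multiplicativity implies that the two crossed products are stably
isomorphic, with no additional cocycle. For quadratic $\alpha$ a
sequence of such isomorphisms returns to the factor it started from,
with the trace rescaled. For $n\ge2$ this factor has property (T).

The paper is organized as follows. Section~\ref{s:main} defines the
factors and states the results, and section~\ref{s:quad} derives the
first examples. Multiplicativity is discussed in section~\ref{s:mult}
and used in section~\ref{s:dual} to prove the stable isomorphisms.
Sections~\ref{s:real} and~\ref{s:alg} treat arbitrary real numbers and
the group of algebraic numbers. The facts about Kazhdan groups that we
need are collected in the appendix.

\section{The factors of the quantum cat maps}
\label{s:main}

Let $M$ be a II$_1$ factor with trace $\tau$. The amplification $M^t$ is
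the corner of $M\ot B(\ell^2)$ cut by a projection of trace $t$. We have
$(M^s)^t\cong M^{st}$ and $\F(M)\subset\F(M\ot N)$ for every finite
factor $N$. If an automorphism of $M\ot B(\ell^2)$ multiplies the trace
by $t$, then $t\in\F(M)$.

The factor $M$ has \emph{property (T)}~\cite{CJ85} if there are a finite
set $F\subset M$ and $\delta>0$ with the following property. Every
$M$--$M$ bimodule that contains a unit vector $\xi$ with
$\|x\xi-\xi x\|\le\delta$ for all $x\in F$ contains a nonzero central
vector, i.e.\ a nonzero vector commuting with all of $M$.

Let a countable group $\Gamma$ act on a countable abelian group $L$,
preserving a bicharacter $b$. We denote by $M(L,b,\Gamma)$ the twisted
group von Neumann algebra of $L\rtimes\Gamma$. It is generated by
unitaries $u(k)$, $k\in L$, and $v(A)$, $A\in\Gamma$, with
\begin{equation}
\label{rel}
\begin{gathered}
u(k)u(l)=b(k,l)\,u(k+l),\qquad v(A)v(B)=v(AB),\\
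v(A)u(k)v(A)^{-1}=u(Ak),
\end{gathered}
\end{equation}
and its trace vanishes on $u(k)v(A)$ unless $k=0$ and $A=1$.

Write $\e(x):=e^{2\pi ix}$. For $x=(x',x'')$ and $y=(y',y'')$ in
$\R^n\times\R^n$ put
\[
\omega(x,y):=x''\cdot y'-x'\cdot y'',\qquad q(x):=x'\cdot x''.
\]
The \emph{theta group} is
\[
\Gamma_\theta:=\{A\in\Sp(2n,\Z)\mid q(Ak)\equiv q(k)\bmod 2
\text{ for all }k\in\Z^{2n}\}.
\]
It contains the matrices congruent to the identity modulo $2$, so it has
finite index. For $n=1$ it is the group studied in~\cite{HB80,Mez02}.
For $\alpha\in\R$ and a subgroup $\Gamma\subset\Gamma_\theta$ we define
\[
M_\alpha(\Gamma):=M\bigl(\Z^{2n},\e(\alpha\omega/2),\Gamma\bigr).
\]
The number $\alpha$ plays the role of Planck's constant, and conjugation
by $v(A)$ is the quantum cat map of $A$. The values $\alpha=1/N$
correspond to the quantization of Hannay and Berry. Here we are
interested in irrational values.

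\begin{theorem}
\label{th1}
Let $\alpha$ be irrational and let $\Gamma$ be a subgroup of
$\Gamma_\theta$. Then $M_\alpha(\Gamma)$ is a II$_1$ factor, and
\begin{equation}
\label{modular}
M_{\frac{a\alpha+b}{c\alpha+d}}(\Gamma)\cong
M_\alpha(\Gamma)^{|c\alpha+d|^n},\qquad
\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL(2,\Z).
\end{equation}
If $n\ge2$ and $\Gamma$ has finite index, then $M_\alpha(\Gamma)$ has
property (T).
\end{theorem}

The elements of the fundamental group supplied by~\eqref{modular} are
quadratic units. Variants of the construction remove this restriction.

\begin{theorem}
\label{th2}
For every finitely generated subgroup $S\subset\R_+^\times$ there is a
separable II$_1$ factor $M$ with property (T) such that $S\subset\F(M)$.
\end{theorem}

\begin{theorem}
\label{th3}
There is a separable II$_1$ factor $M$ with property (T) such that
$\F(M)$ contains every positive algebraic number. In particular,
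$M\cong M\otimes M_k(\mathbb{C})$ for all $k\ge1$, and $\F(M)$ is not
finitely generated.
\end{theorem}

These theorems give inclusions, and we do not determine the fundamental
groups exactly. Our factors are twisted group algebras or algebras of
equivalence relations, so Popa's conjecture for untwisted group algebras
is not decided here.

Several earlier results are related to the proofs. For trivial $\Gamma$
and $n=1$, formula~\eqref{modular} comes from Rieffel's Morita
equivalence of rotation algebras~\cite{Rie81a}. Nawata and
Watatani~\cite{NW10} observed that it puts quadratic units in the
fundamental groups of these C$^*$-algebras. Rieffel's modules were made
equivariant under cyclic groups, by means of metaplectic operators,
in~\cite{ELPW10,BCHL18,CL19}. For $n=1$ the factors $M_\alpha(\Gamma)$
were studied by Nicoara, Popa and Sasyk~\cite{NPS07}. Finally, Popa and
Vaes~\cite{PV11} used dilations of $\R^n$ to obtain equivalence
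\emph{relations} with property (T) and fundamental group $\R_+^\times$.
By Connes' theorem, the factors of those relations cannot have
property~(T).

\section{Quadratic irrationals}
\label{s:quad}

Before turning to the proofs we draw the main consequence of
theorem~\ref{th1}.

\begin{corollary}
\label{cor}
Let $\alpha$ be a real quadratic irrational and
$\Gamma\subset\Gamma_\theta$. Let $\varepsilon$ be a unit of norm one in
$\mathbb{Q}(\alpha)$ such that
$\varepsilon(\Z+\alpha\Z)=\Z+\alpha\Z$. Then
$|\varepsilon|^n\in\F(M_\alpha(\Gamma))$. In particular, for $n\ge2$ the
factor $M_\alpha(\Gamma_\theta)$ has property (T) and an infinite
fundamental group.
\end{corollary}

\begin{proof}
Write $\varepsilon\alpha=a\alpha+b$ and $\varepsilon=c\alpha+d$ with
$a,b,c,d\in\Z$. The determinant $ad-bc$ is the norm of $\varepsilon$,
and $(a\alpha+b)/(c\alpha+d)=\alpha$. Hence~\eqref{modular} gives the
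first statement. By Dirichlet's unit theorem for quadratic orders, there
is such a unit with $|\varepsilon|\ne1$.
\end{proof}

For example, $\alpha=(3+\sqrt5)/2$ satisfies $\alpha=3-1/\alpha$. For
$n=2$ we obtain a factor with property (T) that is isomorphic to its
amplification by $\alpha^2=(7+3\sqrt5)/2$.

The corollary is also of interest for $n=1$. Popa~\cite{Pop06a} proved
that $M_0(\Gamma)$ has trivial fundamental group when $\Gamma$ has
finite index in $\SL(2,\Z)$. We see that this fails for every quadratic
irrational value of the deformation parameter.

\section{Multiplicativity for $\Gamma_\theta$}
\label{s:mult}

The Weyl operators on $L^2(\R^n)$ are
\[
[W(x)f](s):=\e\bigl(x''\cdot s-\tfrac12q(x)\bigr)f(s-x'),\qquad
x\in\R^{2n}.
\]
They satisfy $W(x)W(y)=\e(\omega(x,y)/2)\,W(x+y)$. By the Stone--von
Neumann theorem, every $A\in\Sp(2n,\R)$ has a unitary propagator $U(A)$
obeying the exact Egorov theorem
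\begin{equation}
\label{egorov}
U(A)W(x)U(A)^{-1}=W(Ax),\qquad x\in\R^{2n}.
\end{equation}
It is unique up to a phase and extends to an automorphism of the space
of tempered distributions~\cite[chapter~4]{Fol89}.

\begin{lemma}
\label{lmult}
The phases can be chosen so that $U(AB)=U(A)U(B)$ for all
$A,B\in\Gamma_\theta$.
\end{lemma}

For $n=1$ one can argue exactly as in~\cite[section~4]{Mez02}. The theta
group is generated by
\[
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
T_2=\begin{pmatrix}1&0\\2&1\end{pmatrix},
\]
with defining relations $S^4=1$ and $S^2T_2=T_2S^2$. The Fourier
transform and multiplication by $\e(s^2)$ are propagators of these
matrices, and they satisfy the same relations. For general $n$ we fix
the phases on the one-dimensional space of periodic wavefunctions with
$N=1$. This normalization goes back to Weil~\cite{Wei64}.

\begin{proof}
The comb $\Theta=\sum_{j\in\Z^n}\delta_j$ satisfies
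\begin{equation}
\label{comb}
W(k)\Theta=(-1)^{q(k)}\Theta,\qquad k\in\Z^{2n}.
\end{equation}
Every tempered distribution satisfying~\eqref{comb} is a multiple of
$\Theta$. Indeed, the equations with $k'=0$ force it to have the form
$\sum c_j\delta_j$, and those with $k''=0$ force the $c_j$ to be equal.

If $A\in\Gamma_\theta$, then $U(A)\Theta$ satisfies~\eqref{comb},
by~\eqref{egorov}. We may therefore choose the phase so that
$U(A)\Theta$ is a positive multiple of $\Theta$. Now $U(AB)$ and
$U(A)U(B)$ differ by a scalar of modulus one. Applying both to $\Theta$
shows that this scalar is positive.
\end{proof}

\section{The transformations $\alpha\mapsto\alpha+1$ and
$\alpha\mapsto-1/\alpha$}
\label{s:dual}

We now prove theorem~\ref{th1}, writing $M_\alpha$ for
$M_\alpha(\Gamma)$. That $M_\alpha$ is a factor, and that it has
property (T) in the stated cases, follows from (ii), (iv) and (v) of the
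appendix.

Let $j(\gamma,\alpha)=|c\alpha+d|^n$ for the matrix $\gamma$
in~\eqref{modular}. Since
$j(\gamma\gamma',\alpha)=j(\gamma,\gamma'\alpha)\,j(\gamma',\alpha)$, it
is enough to prove~\eqref{modular}, for all irrational $\alpha$, for the
two generators of $\SL(2,\Z)$.

\subsection{The translation}

We have $q(k+l)-q(k)-q(l)\equiv\omega(k,l)\bmod2$, and $\Gamma$
preserves $q$ modulo $2$. Hence the unitaries $(-1)^{q(k)}u(k)$ and
$v(A)$ of $M_\alpha$ satisfy the relations~\eqref{rel} of
$M_{\alpha+1}$, and they have the required traces. Thus
$M_{\alpha+1}\cong M_\alpha$.

\subsection{The inversion}

We must show that
\begin{equation}
\label{inv}
M_{-1/\alpha}\cong M_\alpha^{|\alpha|^n}.
\end{equation}
This statement is unchanged when $\alpha$ is replaced by $-1/\alpha$.
Moreover, the opposite algebra $M_\alpha^{\rm op}$ is isomorphic to
$M_{-\alpha}$, as one sees by replacing the unitaries $u(k)v(A)$ with
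their adjoints. We may therefore assume that $\alpha>1$.

Let $P$ and $Q$ be the von Neumann algebras on $L^2(\R^n)$ generated by
\[
\{W(\alpha^{1/2}k)\mid k\in\Z^{2n}\}\qquad\text{and}\qquad
\{W(\alpha^{-1/2}k)\mid k\in\Z^{2n}\}
\]
respectively. We use the following theorem of Rieffel~\cite{Rie81b}: the
algebras $P$ and $Q$ are each other's commutants, and each has a
faithful normal tracial state that vanishes on its generators with
$k\ne0$. We call the trace of the second algebra $\tau_Q$.

Take $U$ as in lemma~\ref{lmult}, and let $\lambda$ be the left regular
representation of $\Gamma$. On $L^2(\R^n)\otimes\ell^2(\Gamma)$ define
\[
u(k):=W(\alpha^{1/2}k)\otimes1,\qquad v(A):=U(A)\otimes\lambda(A),
\]
and let $\mathcal N$ be the von Neumann algebra that they generate.
By~\eqref{egorov} and multiplicativity, these operators satisfy the
relations~\eqref{rel} of $M_\alpha$.

Write an operator $X$ on this space as a matrix
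$(X_{B,C})_{B,C\in\Gamma}$. It commutes with $\mathcal N$ if and only if
\[
X_{B,C}\in Q\quad\text{and}\quad X_{AB,AC}=U(A)X_{B,C}U(A)^{-1}
\qquad\text{for all }A,B,C\in\Gamma.
\]
This is the matrix description of the crossed product of $Q$ by the
action ${\rm Ad}\,U$ of $\Gamma$ (see, e.g.~\cite[chapter~X]{Tak03}).
Using~\eqref{egorov} again, we obtain
\begin{equation}
\label{commutant}
\mathcal N'\cong M_{1/\alpha},\qquad\text{with trace }
X\mapsto\tau_Q(X_{1,1}).
\end{equation}

Let $\xi$ be the normalized indicator function of the cube
$[0,\alpha^{-1/2})^n$. Since $\alpha>1$, its translates by
$\alpha^{1/2}\Z^n$ have disjoint supports. Its modulations by
$\alpha^{1/2}\Z^n$ form an orthonormal basis of the functions on the
cube. Hence the vectors $W(\alpha^{1/2}k)\xi$ form an orthonormal basis
of $L^2(E)$, where
\[
E=[0,\alpha^{-1/2})^n+\alpha^{1/2}\Z^n.
\]
The projection $1_E$ lies in $Q$. On $\alpha^{1/2}\Z^n$-periodic
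functions $\tau_Q$ is the mean value, so $\tau_Q(1_E)=\alpha^{-n}$.

The vector $\eta=\xi\otimes\delta_1$ satisfies
$\langle u(k)v(A)\eta,\eta\rangle=0$ unless $k=0$ and $A=1$. Therefore
$\mathcal N$ acts on the closure of $\mathcal N\eta$ as $M_\alpha$ acts
on $L^2(M_\alpha)$. If $p\in\mathcal N'$ is the projection onto this
subspace, it follows that
\[
p\,\mathcal N'p\cong M_\alpha^{\rm op}.
\]
The subspace is $\bigoplus_{A}U(A)L^2(E)\otimes\delta_A$. Thus
$p_{1,1}=1_E$, and $p$ has trace $\alpha^{-n}$. By~\eqref{commutant},
\[
(M_{1/\alpha})^{\alpha^{-n}}\cong M_\alpha^{\rm op}.
\]
Taking opposite algebras and amplifying by $\alpha^n$
gives~\eqref{inv}. This proves theorem~\ref{th1}.

\section{Arbitrary real numbers}
\label{s:real}

The theta group contains the block diagonal matrices
${\rm diag}(A,(A^{T})^{-1})$ with $A\in\SL(n,\Z)$. Their propagators are
the substitutions $f\mapsto f\circ A^{-1}$. For this subgroup
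$M_\alpha\ot B(\ell^2)$ is the crossed product of $L^\infty(\R^n)$ by
the affine group $(\Z+\alpha\Z)^n\rtimes\SL(n,\Z)$, and the units of
corollary~\ref{cor} act as dilations of $\R^n$. The substitutions remain
multiplicative when $A$ has real entries. This suggests replacing
$\Z+\alpha\Z$ by an arbitrary finitely generated ring. No lattice is
then invariant, and the work lies in proving property (T).

Let $S$ be generated by $s_1,\dots,s_m$, and let $R\subset\R$ be the
ring generated by $\sqrt2$ and the numbers $s_i^{\pm1/3}$. Denote by
$\EL_3(R)$ the group generated by the elementary matrices $E_{ij}(r)$,
$r\in R$. The group
\[
G:=R^3\rtimes\EL_3(R)
\]
acts on $\R^3$ by affine maps that preserve Lebesgue measure. The action
is essentially free, and it is ergodic because $R^3$ is dense. Hence
$\mathcal M:=L^\infty(\R^3)\rtimes G$ is a II$_\infty$ factor. We write
$u_g$ for its canonical unitaries and set
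\[
C:=[-\tfrac12,\tfrac12)^3,\qquad p:=1_C,\qquad M:=p\mathcal Mp.
\]
The translates of $C$ by $\Z^3$ give an isomorphism
$\mathcal M\cong M\ot B(\ell^2(\Z^3))$.

The dilation by $s_i^{1/3}$ normalizes $G$ and multiplies Lebesgue
measure by $s_i$. It induces an automorphism of $\mathcal M$ that scales
the trace by $s_i$, so $S\subset\F(M)$. To prove theorem~\ref{th2} it
remains to show that $M$ has property (T).

Let $R_0$ be a finite set of ring generators of $R$ containing $1$. The
matrices $E_{ij}(r)$ with $r\in R_0$ form a finite generating set
$\Sigma$ of $\EL_3(R)$, and $\Sigma\cup\Z^3$ generates $G$. Put
\[
\Lambda_0:=\Z+\sqrt2\,\Z,\qquad \Lambda:=\sum_{r\in R_0}r\Lambda_0,
\qquad H:=\Lambda^3\rtimes\SL(3,\Z)\subset G.
\]
Then $\Lambda_0$ is dense in $\R$, and
\begin{equation}
\label{incl}
g^{-1}\Lambda_0^3\subset\Lambda^3,\qquad g\in\Sigma.
\end{equation}

For $g\in G$ let $y_g:=pu_gp=1_{C\cap gC}\,u_g\in M$. Each $h\in H$
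normalizes $\Z^3$, so it induces a transformation of the torus
$\R^3/\Z^3$, which we identify with $C$. The corresponding unitaries of
$M$ are
\[
w_h:=\sum_{k\in\Z^3}y_{kh},
\]
where $kh$ is the product in $G$. They form a representation of $H$. Let
$\chi_l(x):=\e(l\cdot x)1_C(x)$ for $l\in\Z^3$. Conjugation by $w_h$
permutes the $\chi_l$ up to phases. Thus $(l,h)\mapsto\chi_lw_h$ is a
projective representation of
\[
\widehat H:=(\Z^3\oplus\Lambda^3)\rtimes\SL(3,\Z),
\]
where $\SL(3,\Z)$ acts on the first summand by inverse transposes. Both
$\widehat H$ and $G$ are Kazhdan groups, by (iii) of the appendix.

Let $F\subset M$ consist of the image of a finite generating set of
$\widehat H$ together with the $y_g$, $g\in\Sigma$. Consider a sequence
of $M$--$M$ bimodules $\mathcal K$ with unit vectors $\xi$ such that
\[
\|x\xi-\xi x\|=o(1),\qquad x\in F.
\]
We suppress the index of the sequence. We have to show that $\mathcal K$
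eventually contains a nonzero central vector. Passing to the bimodule
generated by $\xi$, we may assume that $\mathcal K$ is separable.

\subsection{Step 1: invariance under $H$}

Conjugation by $\chi_lw_h$ defines a unitary representation of
$\widehat H$ on $\mathcal K$. By (i) of the appendix we may change $\xi$
by $o(1)$ and assume that it commutes with every $\chi_l$ and every
$w_h$. It then commutes with $L^\infty(C)$.

By amplification, $\mathcal K=p\mathcal Hp$ for a separable
$\mathcal M$--$\mathcal M$ bimodule $\mathcal H$. The vectors of
$\mathcal H$ that commute with $L^\infty(\R^3)$ form a direct integral
$\int^\oplus\mathcal H_x\,dx$ over $\R^3$. Conjugation by $u_g$
decomposes into unitaries $\mathcal H_x\to\mathcal H_{gx}$. In this way
$G$ acts on all measurable sections $\zeta$, taken modulo null sets, and
it preserves pointwise inner products.

If $\zeta$ is square integrable on $C$, then $p\zeta\in\mathcal K$ and
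\[
y_g(p\zeta)-(p\zeta)y_g=\bigl(1_{C\cap gC}(g\zeta-\zeta)\bigr)u_g.
\]
Consequently
\begin{equation}
\label{comm}
\|y_g(p\zeta)-(p\zeta)y_g\|^2=
\int_{C\cap gC}|(g\zeta)(x)-\zeta(x)|^2\,dx,\qquad g\in G.
\end{equation}

Our vector $\xi$ is a section over $C$. Let $\zeta$ be its
$\Z^3$-invariant extension. For $h\in H$ and $k\in\Z^3$, the vector
$\xi$ commutes with $y_{kh}=1_{C\cap khC}\,w_h$. Also $kh\zeta=h\zeta$,
since $h$ normalizes $\Z^3$. By~\eqref{comm}, $h\zeta=\zeta$ on each of
the sets $C\cap khC$, and these sets cover $C$. Both sections are
$\Z^3$-invariant, so
\begin{equation}
\label{Hinv}
h\zeta=\zeta,\qquad h\in H.
\end{equation}

\subsection{Step 2: invariance under $R^3$}

Let $\mathcal E$ be the space of $\Lambda_0^3$-invariant sections. The
pointwise inner product of two such sections is invariant under a dense
group of translations, so it is constant. With this inner product
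$\mathcal E$ is a Hilbert space, which restriction to $C$ identifies
with a closed subspace of $\mathcal K$. The abelian group $R^3$ acts
unitarily on $\mathcal E$.

The section $\zeta$ is a unit vector of $\mathcal E$. By~\eqref{incl}
and~\eqref{Hinv}, $g\zeta\in\mathcal E$ for $g\in\Sigma$. The integrand
in~\eqref{comm} is therefore constant. The set $C\cap gC$ is a
neighbourhood of the origin, and we conclude that
\begin{equation}
\label{almost}
\|g\zeta-\zeta\|_{\mathcal E}=o(1),\qquad g\in\Sigma.
\end{equation}

Let $\mu$ be the spectral measure of $\zeta$ on the compact dual group
$X$ of $R^3$. For $g\in\Sigma$ and $a\in R^3$ we have
\[
\langle a g\zeta,g\zeta\rangle=\langle(g^{-1}ag)\zeta,\zeta\rangle,
\]
so the spectral measure of $g\zeta$ is the image $g_*\mu$ under the dual
action. It follows from~\eqref{almost} that $\|g_*\mu-\mu\|=o(1)$ in
total variation.

The group $G$ need not act on $\mathcal E$. We build a representation of
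it from $\mu$ instead, as in~\cite{CT11}. Let $\nu=\sum_gc_g\,g_*\mu$,
where $g$ runs over $\EL_3(R)$ and the weights $c_g>0$ are summable.
This measure is quasi-invariant, and
\[
(\pi(a)f)(\chi)=\chi(a)f(\chi),\qquad
\pi(g)f=\Bigl(\frac{dg_*\nu}{d\nu}\Bigr)^{1/2}f\circ g^{-1}
\]
define a unitary representation of $G$ on $L^2(X,\nu)$. The unit vector
$f_0=(d\mu/d\nu)^{1/2}$ is fixed by $\Z^3$, because $\zeta$ is. Moreover,
\[
\|\pi(g)f_0-f_0\|^2\le\|g_*\mu-\mu\|=o(1),\qquad g\in\Sigma.
\]
Since $G$ is a Kazhdan group, $f_0$ lies within $o(1)$ of an invariant
vector. A vector fixed by $R^3$ vanishes away from the trivial
character. Hence $\mu$ gives mass $1-o(1)$ to the trivial character.
Equivalently, there is an $R^3$-invariant section $\zeta_0$ with
\begin{equation}
\label{close}
\|\zeta-\zeta_0\|_{\mathcal E}=o(1).
\end{equation}

\subsection{Step 3: invariance under $G$}

The subgroup $R^3$ is normal in $G$. Thus $\EL_3(R)$ acts unitarily on
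the closed subspace $\mathcal E_0\subset\mathcal E$ of $R^3$-invariant
sections. For $g\in\Sigma$ the section $g\zeta-g\zeta_0$ has the same
constant pointwise norm as $\zeta-\zeta_0$. So~\eqref{almost}
and~\eqref{close} give
\[
\|g\zeta_0-\zeta_0\|_{\mathcal E}=o(1),\qquad
\|\zeta_0\|_{\mathcal E}=1-o(1).
\]
As $\EL_3(R)$ is a Kazhdan group, $\mathcal E_0$ eventually contains a
nonzero $G$-invariant section $\zeta_1$.

The vector $p\zeta_1\in\mathcal K$ is nonzero and commutes with
$L^\infty(C)$. By~\eqref{comm} it commutes with every $y_g$, $g\in G$.
The products $fy_g$ with $f\in L^\infty(C)$ span a weakly dense subspace
of $M$, so $p\zeta_1$ is central. This proves theorem~\ref{th2}.

\section{The algebraic numbers}
\label{s:alg}

An infinite tensor product of II$_1$ factors never has property (T). To
prove theorem~\ref{th3} we shall construct instead a Kazhdan group with
infinitely many direct factors. We first show that each algebraic number
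can be obtained from a twisted group algebra.

Let $O$ be a subring of $\R$. The group $\EL_m(O)$ acts on pairs $(x,y)$
of column and row vectors in $O^m$ by $(x,y)\mapsto(Ax,yA^{-1})$. It
preserves the bicharacter $b((x,y),(x',y')):=\e(yx')$. For $m\ge3$ put
\[
P_m(O):=M\bigl(O^m\oplus O^m,b,\EL_m(O)\bigr).
\]
The underlying group has infinite conjugacy classes, because nonzero
vectors have infinite orbits and $(1-A)O^m$ is infinite for $A\ne1$.
Hence $P_m(O)$ is a II$_1$ factor.

\begin{lemma}
\label{lalg}
For every algebraic $t>0$ there is a subring $O\subset\R$, generated by
$1$ and two further elements, such that $t^m\in\F(P_m(O))$ for all
$m\ge3$.
\end{lemma}

\begin{proof}
Let $\beta$ be an algebraic integer that generates $K=\mathbb{Q}(t)$.
Choose an even multiple $D>0$ of the discriminant of $\beta$ such that
$t$ is a unit of $O:=\Z[\beta,1/D]$. Let $\A$ be the product of the
completions of $K$ at the infinite places and at the places dividing
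$D$. Write $\A=\R\times\A'$, where the first factor is the given real
embedding.

The ring $O$ is a cocompact lattice in $\A$, and $K$ is unramified at
the remaining places. Hence there is a character $\psi$ of $\A$, equal
to $\e$ on the first factor, such that the characters of $\A/O$ are
exactly the maps $z\mapsto\psi(yz)$ with $y\in O$~\cite{Tat67}.

Let $G:=(O^m\times O^m)\rtimes\EL_m(O)$ act on $\A^m$ as follows. The
first copy of $O^m$ translates $\R^m$, the second translates $(\A')^m$,
and $\EL_m(O)$ acts linearly. This action preserves Haar measure. The
diagonal copy $\Delta$ of $O^m$ is normal in $G$ and has a fundamental
domain of finite measure. Therefore
\[
L^\infty(\A^m)\rtimes G\cong
\bigl(L^\infty(\A^m/O^m)\rtimes(G/\Delta)\bigr)\ot B(\ell^2(\Delta)).
\]
Here $G/\Delta\cong O^m\rtimes\EL_m(O)$, and $x\in O^m$ acts as the
translation by $(x,0)$. Let $w_x$ be the corresponding unitary and put
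$\chi_y(z):=\psi(yz)$. Then $\chi_yw_x=\e(yx)\,w_x\chi_y$. Thus the
unitaries $u(x,y):=w_x\chi_y$, together with those of $\EL_m(O)$,
identify the first tensor factor with $P_m(O)$.

Multiplication by $(t,1)\in\R\times\A'$ normalizes $G$ and scales the
Haar measure of $\A^m$ by $t^m$. It induces an automorphism of
$P_m(O)\ot B(\ell^2)$ that scales the trace by $t^m$.
\end{proof}

Enumerate the positive algebraic numbers as $s_1,s_2,\dots$, and let
$O_k=\Z[\beta_k,1/D_k]$ be the ring given by lemma~\ref{lalg} for
$t=s_k^{1/(3k)}$. Then
\begin{equation}
\label{sk}
s_k\in\F(P_{3k}(O_k)).
\end{equation}

We join these rings by a device of B.~H.~Neumann~\cite{Neu37}; for its
use with matrix rings see~\cite{KN06}. In the ring $M_k(O_k)$ of
$k\times k$ matrices, let $c_k$ be the cyclic permutation matrix and
$f_k$ the matrix unit in position $(1,1)$. Let $\mathcal R$ be the
unital subring of $\prod_{k\ge1}M_k(O_k)$ generated by the five
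sequences
\[
c=(c_k),\qquad c^{-1},\qquad f=(f_k),\qquad(\beta_kf_k),\qquad
(D_k^{-1}f_k).
\]

\begin{lemma}
Each $M_k(O_k)$ is contained in $\mathcal R$, and is therefore a direct
factor of $\mathcal R$.
\end{lemma}

\begin{proof}
The $k$-th component of $fc^jf$ is $f_k$ if $k$ divides $j$, and is zero
otherwise. By induction on $k$, the ring $\mathcal R$ contains the
sequence whose only nonzero component is $f_k$. Multiplying this
sequence by the last two generators, and on both sides by powers of $c$,
we generate all of $M_k(O_k)$. The identity of this ring is a central
idempotent of $\mathcal R$.
\end{proof}

Let $L:=(\mathcal Rf)^3\oplus(f\mathcal R)^3$, regarded as pairs of
columns and rows, with $\EL_3(\mathcal R)$ acting as above. For a row
$y$ and a column $x$, the product $yx$ lies in $f\mathcal Rf$, which we
identify with a subgroup of $\prod_kO_k$. The character
$(r_k)\mapsto\e(\sum_kr_k)$ of $\bigoplus_kO_k$ extends to a character
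$\chi$ of $\prod_kO_k$, because the circle group is divisible. Set
\[
b((x,y),(x',y')):=\chi(yx'),\qquad M:=M(L,b,\EL_3(\mathcal R)).
\]

The group $L\rtimes\EL_3(\mathcal R)$ is a Kazhdan group, by (iii) of
the appendix. Since $\EL_3(M_k(O_k))=\EL_{3k}(O_k)$, it lies between the
direct sum and the direct product of the groups underlying the
$P_{3k}(O_k)$. It therefore has infinite conjugacy classes. By (iv) and
(v) of the appendix, $M$ is a II$_1$ factor with property (T).

For each $k$, the splitting $\mathcal R=M_k(O_k)\times\mathcal R'$
splits $L$, $\EL_3(\mathcal R)$ and $b$ accordingly. Hence
$M\cong P_{3k}(O_k)\ot N_k$ for a finite factor $N_k$. By~\eqref{sk},
$s_k\in\F(M)$. This proves theorem~\ref{th3}.

\appendix
\section{Some properties of Kazhdan groups}

A Kazhdan group is a countable group with property (T). Our general
reference is~\cite{BHV08}. We use the following facts.

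\begin{enumerate}
\item[(i)] A Kazhdan group $G$ is finitely generated. For every finite
generating set $\Sigma$ there is a constant $\kappa$ such that, in any
unitary representation, every vector $\xi$ lies within
$\kappa\max_{g\in\Sigma}\|g\xi-\xi\|$ of an invariant
vector~\cite[chapter~1]{BHV08}.

\item[(ii)] If $n\ge2$ and $\Gamma$ has finite index in $\Sp(2n,\Z)$,
then $\Z^{2n}\rtimes\Gamma$ is a Kazhdan group. It is a lattice in
$\R^{2n}\rtimes\Sp(2n,\R)$, which has property
(T)~\cite[sections~1.5 and~1.7]{BHV08}.

\item[(iii)] Let $R$ be a finitely generated unital ring, not
necessarily commutative. Then $\EL_3(R)$ is a Kazhdan group~\cite{EJ10},
and the pair $(R^2\rtimes\EL_2(R),R^2)$ has relative property
(T)~\cite{Sha99,Kas07}. Hence $R^3\rtimes\EL_3(R)$ is a Kazhdan group.
The same holds for row vectors, by passing to the opposite ring.

More generally, $L\rtimes\EL_3(R)$ is a Kazhdan group if $L$ is a finite
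direct sum of quotients $L_i$ of the column and row modules. Indeed,
each $L_i\rtimes\EL_3(R)$ is a Kazhdan group, so by (i) it moves a
sufficiently invariant vector uniformly little. Every element of
$L\rtimes\EL_3(R)$ is a product of a bounded number of elements of these
subgroups. The closed convex hull of the orbit of the vector therefore
contains a nonzero invariant vector.

\item[(iv)] If a II$_1$ factor is generated by a projective unitary
representation $g\mapsto u_g$ of a Kazhdan group, then it has property
(T). On any bimodule, $\xi\mapsto u_g\xi u_g^*$ is a true unitary
representation, and its invariant vectors are the central vectors.

\item[(v)] For a central element of $M(L,b,\Gamma)$, the moduli of the
Fourier coefficients are square summable and constant on conjugacy
classes. Hence the algebra is a factor if all nontrivial conjugacy
classes are infinite. For $M_\alpha(\Gamma)$, the class of $(k,A)$ is
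infinite when $A\ne1$. Moreover, conjugation by $u(l)$ multiplies the
coefficient of $u(k)$ by $\e(\alpha\omega(l,k))$. So $M_\alpha(\Gamma)$
is a factor for every $\Gamma$ when $\alpha$ is irrational.
\end{enumerate}

\end{document}
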